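# Closed elastic flows can migrate arbitrarily far: a solution of Huisken's problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Huisken asked whether the length-penalised elastic flow can carry a closed planar curve from the upper half-plane into the lower half-plane. We prove that it can. In fact, every disc, however small, contains a smooth closed curve whose flow stays embedded and converges to a circle with any prescribed centre. The proof rests on a homogenisation theorem: curves finely corrugated by Euler's rectangular elastica can follow any smooth solution of a forward–backward parabolic system, and then lose their corrugations at a prescribed moment.

## 1. Introduction

We identify $\mathbb R^2$ with $\mathbb C$ and put $\mathbb S=\mathbb R/2\pi\mathbb Z$. An immersed curve has arclength $s$, unit tangent $\mathbf t$, normal $\nu=i\mathbf t$, curvature $k$ and length $L$. For $\lambda\ge0$, the *$\lambda$-elastic flow* is the $L^2$-gradient flow of $E_\lambda=\int(\frac12k^2+\lambda)\,ds$:
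$$\langle\gamma_t,\nu\rangle=V:=-\big(k_{ss}+\tfrac12k^3-\lambda k\big).\tag{1}$$
The tangential velocity only affects the parametrisation, and we leave it free.

### Previous results

Smooth closed initial curves have unique global solutions, which for $\lambda>0$ subconverge to critical points after translation (Dziuk–Kuwert–Schätzle [5]; see the survey [10]).

Wheeler [16] studied whether the translations are needed for the generalised Helfrich flow, which reduces to (1) when its ambient data are constant. Under suitable hypotheses that break translation invariance, he confined the flow to an explicit ball. In the invariant case he remarked that it "seems difficult to imprison the flow a-priori in a great ball", and used a Łojasiewicz–Simon inequality instead. Full convergence of (1) for $\lambda>0$ is also proved by Mantegazza and Pozzetta [11]. These convergence arguments do not say where the limit is.

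**Huisken's problem** ([11, Remark 1.3], [10, p. 118]) is the basic question about its location. *For $\lambda>0$, can a closed curve that starts in the upper half-plane lie entirely in the lower half-plane at a later time?*

Such migration has been constructed for open arcs with pinned endpoints, by Kemmochi and Miura [8] for the length-preserving flow and by Miura [12] for (1). For closed curves, Novaga [13] recently excluded migration for the free ($\lambda=0$) and length-preserving flows when $L\int k^2ds\le4\pi^2+\frac83$. The original problem remained open.

### New results

**Theorem 1.** *Let $\lambda>0$, $r>0$ and $p\in\mathbb R^2$. There is a smooth embedded closed curve in $B_r(0)$, of length less than $r$, whose $\lambda$-elastic flow is embedded for all $t\ge0$ and converges smoothly, up to reparametrisation, to the circle of radius $(2\lambda)^{-1/2}$ centred at $p$.*

Translating the disc into the upper half-plane and taking $p$ far below it solves Huisken's problem. The flow lies in the lower half-plane at all large times. In particular, no confining ball can depend only on $\lambda$ and the position and length of the initial curve.

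By Section 6, migration persists under $C^1$-small perturbations of our initial curves. Multiple covers give examples of every nonzero turning number. We do not settle migration for the free or length-preserving flows.

The main tool concerns the system
$$X_t=c_*\,\frac{X_{xx}^\top-X_{xx}^\perp}{|X_x|^4}\tag{2}$$
for immersions $X(\cdot,t):\mathbb S\to\mathbb C$. Here $\top$ and $\perp$ denote the components parallel and orthogonal to $X_x$, and $c_*>0$ is a universal constant defined in Section 2. The system is forward parabolic in the tangential direction and backward parabolic in the normal direction.

**Theorem 2.** *Let $\lambda\ge0$ and $\eta,T>0$. Let $X$ be a smooth solution of (2) on a neighbourhood of the time interval $[-T,0]$. There are a smooth closed $\lambda$-elastic flow $\gamma$ and a time $t_*\in(0,\eta)$ such that:*

1. *$\sup|\gamma(\cdot,0)-X(\cdot,-T)|<\eta$, and $L(\gamma(\cdot,0))\le C_0L(X(\cdot,-T))$ with $C_0$ universal;*
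2. *$\gamma(\cdot,t_*)$ is a normal graph over $X(\cdot,0)$ with $C^1$ norm less than $\eta$;*
3. *if all the curves $X(\cdot,t)$ are embedded, then so is $\gamma(\cdot,t)$ for $0\le t\le t_*$.*

To obtain Theorem 1, we find a solution of (2) that grows from the origin into a convex curve which curve shortening flow contracts to a *different* point. Theorem 2 reproduces the growth by an elastic flow. At large scales (1) is close to curve shortening flow, so it also reproduces the contraction. Scaling makes the displacement arbitrarily large.

**Related ideas.** Andrews and Wheeler [1] used the rectangular elastica to construct dihedrally symmetric "jellyfish" expanders of the free flow. Formally, these correspond to the circular solution of (2). We use two-scale expansions, solvability by duality and Carleman estimates in the manner of Hörmander, and Grenier's device [7] of beating an instability by a high-order approximation. Standard linear parabolic theory is used freely.

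## 2. The rectangular elastica

On any curve,
$$F:=\tfrac12k^2\mathbf t+k_s\nu\quad\text{satisfies}\quad F_s=\big(k_{ss}+\tfrac12k^3\big)\nu.\tag{3}$$
Up to similarity, the only non-straight solution of $k_{ss}+\frac12k^3=0$ is the rectangular elastica. Its vector $F$ is a nonzero constant, and we rotate so that $F=P>0$. The tangent angle $\theta$ then satisfies
$$\tfrac12k^2=P\cos\theta,\qquad k_s=-P\sin\theta.$$
The curve is periodic and its real part is strictly increasing. We scale it and parametrise it with constant speed $\ell$ as
$$\mathsf e(y)=y+q(y),\qquad q(y+2\pi)=q(y),$$
with $k$ even and $\theta$ odd. In $[-\pi,\pi]$ the only zeros of $k$ are $\pm\pi/2$, and they are simple. We have $\theta(\pm\pi/2)=\pm\pi/2$, and $|\theta|<\pi/2$ elsewhere in this interval.

Let $\mathsf n$ be the normal of $\mathsf e$, and put $c_*=3P/\ell$. Write $\operatorname{av}$ for the mean over a period in $y$. Since $\int k_s^2=\frac12\int k^4$, we have $\operatorname{av}\sin^2\theta=2\operatorname{av}\cos^2\theta$. Hence
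$$M:=\operatorname{av}(\mathsf n\otimes\mathsf n)=\operatorname{diag}\big(\tfrac23,\tfrac13\big).\tag{4}$$

The linearisation of $k_{ss}+\frac12k^3$ at $\mathsf e$ in the direction $u\mathsf n$ is the symmetric operator
$$Ju=u_{ssss}+\tfrac52(k^2u_s)_s+\big(3k_s^2-\tfrac12k^4\big)u,\qquad\partial_s=\ell^{-1}\partial_y.$$
Similarities give four independent solutions of $Ju=0$ on $\mathbb R$, and therefore all solutions:
$$u=\langle a+b\,\mathsf e,\mathsf n\rangle,\qquad a,b\in\mathbb C.\tag{5}$$
The periodic ones are those with $b=0$.

We first connect $\mathsf e$ to a straight line. For the linear instability of $\mathsf e$ see also [4]. The primitive of $\sqrt{\cos\theta}$ used below is familiar from [3].

**Lemma 3.** *There is a smooth $0$-elastic flow $\mathsf h(y,\sigma)$, defined for all times $\sigma\in\mathbb R$, with $\mathsf h(y+2\pi,\sigma)=\mathsf h(y,\sigma)+2\pi$, such that:*

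1. *for some $\mu>0$, the difference $\mathsf h-\mathsf e$ and all its derivatives are $O(e^{\mu\sigma})$ as $\sigma\to-\infty$;*
2. *$\Theta(\sigma):=\max_y|\arg\mathsf h_y|$ is always less than $\pi/2$, and tends to $0$ as $\sigma\to+\infty$.*

*Proof.* Integration by parts gives $\int kJk\,ds=-\frac16\int k^6ds<0$. So the lowest eigenvalue $-\mu$ of $J$ on even periodic functions is negative. Let $\varphi$ be an eigenfunction. We have the identity
$$u_{ss}^2-\tfrac52k^2u_s^2+\big(3k_s^2-\tfrac12k^4\big)u^2=\Big(u_{ss}+k^2u-\frac{k_s}ku_s\Big)^2-\Big(2k^2uu_s-3kk_su^2-\frac{k_s}ku_s^2\Big)_s.$$
It shows that $\int uJu\,ds\ge0$ if $u$ is periodic and $u_s$ vanishes at the zeros of $k$. Thus $\varphi_s(\pi/2)\ne0$, and we take $\varphi_s(\pi/2)<0$.

The unstable manifold construction gives, for $\sigma\le\sigma_0$, a flow $\mathsf h=\mathsf e+\beta\mathsf n$ with $\beta$ even and
$$\beta=e^{\mu\sigma}\varphi+O(e^{3\mu\sigma/2}),$$
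together with all derivatives. Indeed, $e^{-\sigma J}$ grows at rate $\mu$ on even functions, so Duhamel's formula from $-\infty$ is a contraction for the remainder in Hölder spaces with weight $e^{3\mu\sigma/2}$.

The tangent angle of $\mathsf h$ is $\theta+\arctan(\beta_s/(1-k\beta))$. By the sign of $\varphi_s(\pi/2)$, after decreasing $\sigma_0$ we have $\Theta<\pi/2$ for $\sigma\le\sigma_0$.

The curvature estimates in the proof of [5, Theorem 3.2] use only that $k$ is periodic in arclength, with period bounded below and $\int k^2ds$ bounded above. They therefore continue $\mathsf h$ for all time, with all arclength derivatives of $k$ bounded. Its energy per period is decreasing and strictly below that of $\mathsf e$.

By symmetry the tangent angle, again denoted $\theta$, has range $[-\Theta,\Theta]$. While $\Theta\le\pi/2$, integration over a period gives
$$4\int_0^\Theta\sqrt{\cos\vartheta}\,d\vartheta\le\int|k|\sqrt{\cos\theta}\,ds\le\Big(2\pi\int k^2ds\Big)^{1/2}.\tag{6}$$
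For $\mathsf e$ both inequalities are equalities, with $\Theta=\pi/2$. Hence $\Theta\le\Theta_0<\pi/2$ for $\sigma\ge\sigma_0$, and the length of a period stays bounded.

Since $\iint V^2ds\,d\sigma<\infty$, a sequence of translated time slices converges to a periodic solution of $k_{ss}+\frac12k^3=0$ with $|\theta|\le\Theta_0$. This is a line, because the tangent angle of a rectangular elastica has oscillation $\pi$. So the energy decreases to zero, and (6) gives $\Theta\to0$. ∎

The next lemma says that approximate solutions of $J\phi=0$ on a long circle are slowly varying translations.

**Lemma 4.** *Let $\chi\in C_c^\infty(-1,1)$ be even with integral $1$, and put $\chi_R=R^{-1}\chi(\cdot/R)$. For $N\in\mathbb N$ and $\phi\in H^4(\mathbb R/2\pi N\mathbb Z)$, set $Y=M^{-1}\chi_R*(\phi\,\mathsf n)$. For all large $R$, the $L^2$ norms satisfy*
$$\|\partial_y^jY\|\le C_jR^{-j}\|\phi\|,\qquad\|\phi-\langle Y,\mathsf n\rangle\|\le CR^{-1}\|\phi\|+C_R\|J\phi\|.$$
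*The constants are independent of $N$, and only $C_R$ depends on $R$.*

*Proof.* The first bound is Young's inequality. For the second, lift $\phi$ to $\mathbb R$. On $U=(y_0-2R,y_0+2R)$ write $\phi=\phi_0+\phi_1$, where $J\phi_0=0$ and $\phi_1$ has zero Cauchy data at $y_0$. Then $\|\phi_1\|_{L^2(U)}\le C_R\|J\phi\|_{L^2(U)}$.

By (5), $\phi_0=\langle a+b(y-y_0)+bq,\mathsf n\rangle$ for some $a,b$. Since $M$ is positive definite, averaging gives, for large $R$,
$$R\big(|a|^2+R^2|b|^2\big)\le C\|\phi_0\|^2_{L^2(U)}.$$
The matrix $\mathsf n\otimes\mathsf n-M$ has a bounded primitive. One integration by parts therefore yields, for $|y-y_0|<R$,
$$M^{-1}\chi_R*(\phi_0\mathsf n)=a+b(y-y_0)+O\big(|a|/R+|b|\big).$$
Consequently
$$\|\phi-\langle Y,\mathsf n\rangle\|_{L^2(y_0-R,y_0+R)}\le CR^{-1}\|\phi\|_{L^2(U)}+C_R\|J\phi\|_{L^2(U)}.$$
Square this and integrate over $y_0\in[0,2\pi N]$. ∎

## 3. Solvability of the linearisation of (2)

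Let $X$ be as in Theorem 2. Choose bounded open intervals $I=(t_-,t_+)$ and $I'$ with $[-T,0]\subset I\Subset I'$, such that $X$ solves (2) on $\overline{I'}$. The linearisation of (2) at $X$ has the form
$$\mathcal L_0Z=Z_t-AZ_{xx}-A_1Z_x.$$
Here $A$ is $c_*|X_x|^{-4}$ times reflection in the tangent line, so it is symmetric and invertible. The Cauchy problem is ill posed, but we do not need to prescribe initial data.

**Lemma 5.** *For every smooth $G:\mathbb S\times\overline{I'}\to\mathbb C$ there is a smooth solution of $\mathcal L_0Z=G$ on $\mathbb S\times\overline I$ with*
$$\|Z\|_{L^2(I;H^{m+2})}+\|Z_t\|_{L^2(I;H^m)}\le C_m\|G\|_{L^2(I';H^m)}\qquad(m\ge0).$$

*Proof.* For this proof translate time so that $I'\subset(0,\infty)$. Norms are in $L^2(\mathbb S\times I')$. Put $S=\partial_xA\partial_x$. For $\psi\in C_c^\infty(\mathbb S\times I')$ we have
$$\mathcal L_0^*\psi=-(\psi_t+S\psi)+O(|\psi|+|\psi_x|).$$
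Let $f(t)=e^{\beta t}$ with $\beta\ge1$, and set $\zeta=e^f\psi$ and $H=S-f'$. Then $e^f(\psi_t+S\psi)=\zeta_t+H\zeta$. Integrating the cross term by parts in time gives
$$\|\zeta_t+H\zeta\|^2\ge\|H\zeta\|^2+\beta\iint f'|\zeta|^2-C\|\zeta_x\|^2.$$
Pairing $H\zeta$ with $A^{-1}\zeta$ gives
$$\|\zeta_x\|^2\le C\|H\zeta\|\|\zeta\|+C\iint f'|\zeta|^2.$$
The constants do not depend on $\beta$. It follows that $\|\zeta\|+\|\zeta_x\|\le o(1)\|\zeta_t+H\zeta\|$ as $\beta\to\infty$. Fixing $\beta$ large absorbs the lower-order terms, and we obtain $\|\psi\|\le C\|\mathcal L_0^*\psi\|$.

By the Hahn–Banach theorem there is a distributional solution $Z$ with $\|Z\|\le C\|G\|$. In the tangent–normal frame of $X$, the system consists of one forward and one backward scalar parabolic equation, coupled only through terms of order at most one. Interior regularity for these scalar equations, applied repeatedly, gives smoothness and the estimates on $I$. ∎

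## 4. Proof of Theorem 2

Let $\varepsilon=1/N$, with $N$ a large integer. In this section the time variable of the elastic flow is $\varepsilon^2(t+T)$. Equation (1) becomes
$$\mathcal R(\gamma):=\varepsilon\langle\gamma_t,\nu\rangle+\varepsilon^3\big(k_{ss}+\tfrac12k^3-\lambda k\big)=0.$$
By scaling, there is a fixed function $\mathcal F$, smooth where $\gamma_x\ne0$, such that
$$\mathcal R(\gamma)=\mathcal F\big(\varepsilon\gamma_t,\ \gamma_x,\ (\varepsilon\partial_x)\gamma_x,\ (\varepsilon\partial_x)^2\gamma_x,\ (\varepsilon\partial_x)^3\gamma_x,\ \varepsilon^2\lambda\big).\tag{7}$$

The *fast variables* are $y=x/\varepsilon$ and $\tau=t/\varepsilon^2$. When making expansions we regard $y\in\mathbb S$ as independent of $x$, so that $\varepsilon\partial_x$ becomes $D=\partial_y+\varepsilon\partial_x$. Bounds on residuals and on coefficients of operators include all their derivatives in the fast variables. Write
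$$\rho=|X_x|,\qquad n=\rho^{-1}X_x\,\mathsf n(y).$$
The integer $K\ge2$ will be fixed in §4.4.

### 4.1. A corrugated approximate solution

For the moment let $X$ be any smooth family of immersions, and consider
$$\gamma=X+\varepsilon X_xq(y)+\sum_{j=1}^K\varepsilon^{j+1}w_j(x,y,t)\,n.\tag{8}$$
Then $\gamma_x=X_x\mathsf e'(y)+O(\varepsilon)$. By (7), $\mathcal R(\gamma)$ is smooth in $(x,y,t,\varepsilon)$ and vanishes at $\varepsilon=0$. Its coefficient of $\varepsilon^j$ is $\rho^{-4}Jw_j$ plus an expression in $X,w_1,\dots,w_{j-1}$.

The periodic kernel of $J$ consists of the functions $\langle a,n\rangle$ with $a\in\mathbb C$. Choose $w_j$ orthogonal to this kernel so that the coefficient of $\varepsilon^j$ lies in the kernel. This defines $w_j$ as a smooth function of $y$ and finitely many derivatives of $X$, and gives
$$\mathcal R(\gamma)=\sum_{j=1}^K\varepsilon^j\langle\mathcal M_j[X],n\rangle+O(\varepsilon^{K+1}).\tag{9}$$
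The $\mathcal M_j$ are smooth nonlinear differential operators, independent of $y$.

We compute $\mathcal M_1$. The coefficient of $\varepsilon$ has the form
$$\langle X_t,n\rangle+g(y,X_x,X_{xx})+\rho^{-4}Jw_1.$$
Its first term already lies in the kernel, so $w_1$ depends only on $(y,X_x,X_{xx})$. Identity (3) reads
$$D(\varepsilon^2F)=\varepsilon^3\big(k_{ss}+\tfrac12k^3\big)|\gamma_x|\nu,$$
and $\varepsilon^2F=PX_x/\rho^3+O(\varepsilon)$. Taking the coefficient of $\varepsilon$ and averaging in $y$ gives
$$\ell\rho\operatorname{av}(gn)=P\,\partial_x(X_x/\rho^3)=P\rho^{-3}\big(X_{xx}^\perp-2X_{xx}^\top\big).$$
By (4), $\operatorname{av}(\langle a,n\rangle n)=\frac23a^\top+\frac13a^\perp$. Therefore
$$\mathcal M_1[X]=X_t-c_*\rho^{-4}\big(X_{xx}^\top-X_{xx}^\perp\big).$$

Now return to the given solution $X$ of (2). In (8), including in $w_j$ and $n$, replace $X$ by $X^\varepsilon=X+\sum_{j=1}^{K-1}\varepsilon^jX_j$. The condition $\sum_j\varepsilon^j\mathcal M_j[X^\varepsilon]=O(\varepsilon^{K+1})$ is a sequence of equations $\mathcal L_0X_j=G_j$, where $G_j$ is determined by the earlier terms. Lemma 5 solves them on $\overline I$, after extending each $G_j$ smoothly.

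We obtain a family $\gamma^o$ with $\mathcal R(\gamma^o)=O(\varepsilon^{K+1})$. It has the form
$$\gamma^o=X^\varepsilon+\varepsilon X^\varepsilon_xq(y)+\varepsilon^2\mathcal H(y,X^\varepsilon_x,X^\varepsilon_{xx})+\varepsilon^3\mathcal S(x,y,t,\varepsilon),\tag{10}$$
with $\mathcal H$ and $\mathcal S$ smooth. From now on $\rho$ and $n$ refer to $X$.

### 4.2. The linear estimate

Substitute $y=x/\varepsilon$ and define
$$\mathcal Lu=\frac d{d\alpha}\Big|_{\alpha=0}\mathcal R(\gamma^o+\alpha\varepsilon u\nu).$$
We regard $\mathcal L$ as an operator in $(y,\tau)\in(\mathbb R/2\pi N\mathbb Z)\times\varepsilon^{-2}I$. Let $\|\cdot\|$ be the $L^2(dy\,d\tau)$ norm, and let $\|\cdot\|_4$ be the $L^2_\tau H^4_y$ norm. Although $J$ has negative spectrum and the time interval has length of order $\varepsilon^{-2}$, the following estimate loses only a power of $\varepsilon$.

**Proposition 6.** *For small $\varepsilon$ and all smooth compactly supported $\phi$,*
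$$\|\phi\|_4\le C\varepsilon^{-2}\|\mathcal L^*\phi\|.$$

*Proof.* **Step 1: $\phi$ is nearly a slowly varying translation.** We have $\mathcal L=\partial_\tau+\rho^{-4}J+O(\varepsilon)$, where the error is an operator in $y$ of order at most four. Thus $\mathcal L^*=-\partial_\tau+S+O(\varepsilon)$ with the symmetric operator $S=\rho^{-2}J\rho^{-2}$. The coefficients of $S_\tau$ are $O(\varepsilon^2)$, and
$$\|(-\partial_\tau+S)\phi\|^2=\|\phi_\tau\|^2+\|S\phi\|^2+(S_\tau\phi,\phi).$$
Together with the elliptic estimate $\|\phi\|_4\le C(\|J\phi\|+\|\phi\|)$, this gives
$$\|J\phi\|\le C\|\mathcal L^*\phi\|+C\varepsilon\|\phi\|.\tag{11}$$

Apply Lemma 4 on each time slice and set $G=\rho^{-1}X_xY$. Then $\langle G,n\rangle=\langle Y,\mathsf n\rangle$, and
$$\|G\|\le C\|\phi\|,\qquad\varepsilon^j\|\partial_x^jG\|\le C(R^{-1}+\varepsilon)\|\phi\|\quad(1\le j\le4).$$
Extend $G$ by zero to $I'$ and solve $\mathcal L_0Z=G$ by Lemma 5. Since $dy\,d\tau$ is a constant multiple of $dx\,dt$, we get
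$$\begin{aligned}\|Z\|+\|Z_x\|+\|Z_{xx}\|+\|Z_t\|&\le C\|\phi\|,\\ \varepsilon^j\big(\|\partial_x^{j+2}Z\|+\|\partial_x^jZ_t\|\big)&\le C(R^{-1}+\varepsilon)\|\phi\|\qquad(1\le j\le4).\end{aligned}\tag{12}$$

**Step 2: a test function.** In (10), replace $X^\varepsilon$ by $X^\varepsilon+\alpha Z$, keep $\mathcal S$ fixed, and differentiate at $\alpha=0$. The resulting variation is
$$W=Z+\varepsilon Z_xq+\varepsilon^2(\mathcal H_1Z_x+\mathcal H_2Z_{xx}),$$
where $\mathcal H_1,\mathcal H_2$ are matrices depending smoothly on $(x,y,t,\varepsilon)$. By (7), the corresponding variation of $\mathcal R$ has the form
$$\mathcal R'W=\sum_{j=1}^6\varepsilon^{j-1}\langle a_j,\partial_x^jZ\rangle+\sum_{j=0}^2\varepsilon^{j+1}\langle b_j,\partial_x^jZ_t\rangle.$$
The coefficients are smooth in $(x,y,t,\varepsilon)$ and independent of $Z$.

To identify them, suppose temporarily that $Z$ is an arbitrary smooth field independent of $\varepsilon$. By §4.1, the residual of the varied curve is smooth in $(\alpha,\varepsilon)$ and equals
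$$\varepsilon\big\langle\mathcal M_1[X+\alpha Z],\,n[X+\alpha Z]\big\rangle+O(\varepsilon^2).$$
Since $\mathcal M_1[X]=0$, it follows that $\mathcal R'W=\varepsilon\langle\mathcal L_0Z,n\rangle+O(\varepsilon^2)$. This determines $a_1$ modulo $\varepsilon^2$, and $a_2,b_0$ modulo $\varepsilon$. Hence, for every $Z$,
$$\big|\varepsilon^{-1}\mathcal R'W-\langle\mathcal L_0Z,n\rangle\big|\le C\varepsilon\big(|Z_x|+|Z_{xx}|+|Z_t|\big)+C\sum_{j=1}^4\varepsilon^j\big(|\partial_x^{j+2}Z|+|\partial_x^jZ_t|\big).\tag{13}$$

Now take $Z$ from Step 1 and put $u=\varepsilon^{-2}\langle W,\nu\rangle$. By (12), $\|W\|\le C\|\phi\|$ and $\|u\|\le C\varepsilon^{-2}\|\phi\|$. Invariance of $\mathcal R$ under time-dependent reparametrisations gives
$$\varepsilon^{-1}\mathcal R'W=\mathcal Lu+\varepsilon^{-1}\langle W,\mathbf t\rangle\,\partial_s\mathcal R(\gamma^o)=\mathcal Lu+O(\varepsilon^{K-1}|W|).$$
Combining this with Lemma 4 and (11)–(13), we find
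$$\|\mathcal Lu-\phi\|\le(CR^{-1}+C_R\varepsilon)\|\phi\|+C_R\|\mathcal L^*\phi\|.$$

**Step 3: conclusion.** Fix $R$ large, and then take $\varepsilon$ small enough that $CR^{-1}+C_R\varepsilon\le\frac12$. Then
$$\|\phi\|^2=(u,\mathcal L^*\phi)-(\mathcal Lu-\phi,\phi)\le C\varepsilon^{-2}\|\phi\|\|\mathcal L^*\phi\|+\tfrac12\|\phi\|^2.$$
This bounds $\|\phi\|$. Estimate (11) and the elliptic estimate then bound $\|\phi\|_4$. ∎

### 4.3. Removing the corrugations

Put $\rho_0(x)=|X_x(x,0)|$ and $\sigma=\tau/\rho_0(x)^4$. Given $\eta_1>0$, use Lemma 3 to fix $\tau_*>0$ such that $\Theta(\tau_*/\rho_0(x)^4)<\eta_1$ for every $x$. For $\varepsilon^{-2}t_-\le\tau\le\tau_*+1$ define
$$\gamma^a=\gamma^o+\varepsilon B,\qquad B=X_x(x,0)\Big(\mathsf h(y,\sigma)-\mathsf e(y)+\sum_{j=1}^K\varepsilon^j\beta_j(x,y,\sigma)\,\nu_{\mathsf h}(y,\sigma)\Big).$$
We shall choose the $\beta_j$ to decay exponentially as $\sigma\to-\infty$. Since $|t|\,|\mathsf h_y-\mathsf e'|=O(\varepsilon^2)$, we then have
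$$\gamma^a=X+O(\varepsilon),\qquad\gamma^a_x=X_x(x,t)\,\mathsf h_y(y,\sigma)+O(\varepsilon).\tag{14}$$
In particular $|\gamma^a_x|$ is bounded below.

By (7), the difference $\mathcal R(\gamma^a)-\mathcal R(\gamma^o)$ is a smooth function of $(x,y,t,\varepsilon)$ and of $B_\tau,DB,\dots,D^4B$. It vanishes when the latter arguments vanish. Substitute $t=\varepsilon^2\tau$ and expand in $\varepsilon$ at fixed $(x,y,\tau)$.

The constant term is zero, because $X_x(x,0)\mathsf h(y,\tau/\rho_0^4)$ is a $0$-elastic flow in $(y,\tau)$. The coefficient of $\varepsilon^j$ vanishes precisely when
$$\mathcal L_{\mathsf h}\beta_j=f_j.\tag{15}$$
Here $\mathcal L_{\mathsf h}=\partial_\sigma+J+O(e^{\mu\sigma})$ is the linearised flow along $\mathsf h$, and does not depend on $x$. Each term of $f_j$ contains a factor bounded by $\mathsf h-\mathsf e$, an earlier $\beta_i$, or their derivatives. Its other factors grow at most polynomially as $\sigma\to-\infty$. The same holds for the derivatives of $f_j$.

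Choose $\mu_0\in(0,\mu)$ so that $J$ has no periodic eigenvalue in $[-\mu_0,0)$. Then choose $\mu_0>\mu_1>\dots>\mu_K>\mu_0/2$. We solve (15) inductively, with $\beta_j$ and all its derivatives $O(e^{\mu_j\sigma})$.

On $\mathbb S\times(-\infty,\sigma_1)$, the operator $\partial_\sigma+J$ has a right inverse from $e^{\mu_j\sigma}L^2$ to $e^{\mu_j\sigma}L^2_\sigma H^4_y$, with norm independent of $\sigma_1$. To construct it, integrate the nonnegative eigenmodes from $-\infty$ and the negative ones from $\sigma_1$. For $\sigma_1$ sufficiently negative, a Neumann series gives a right inverse of $\mathcal L_{\mathsf h}$.

The function $f_j$ lies in the weighted space, since $\mu_j<\mu_{j-1}$. We apply the right inverse and continue the solution to all later $\sigma$ by the linear Cauchy problem. This construction commutes with $\partial_x$, and interior estimates give the required pointwise bounds.

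Exponential decay also absorbs the powers of $\tau$ in the Taylor remainder. Thus
$$\mathcal R(\gamma^a)=O(\varepsilon^{K+1}).\tag{16}$$

Let $\mathcal L_a$ be the linearisation at $\gamma^a$, defined as in §4.2. It is $\partial_\tau$ plus a uniformly elliptic operator of order four in $y$, with positive leading coefficient. It has two further properties.

* The coefficients of $\mathcal L_a-\mathcal L$ are $O(e^{c\tau})$, where $c=\mu_0/(2\max\rho_0^4)$ is independent of $K$.
* For $\varepsilon\le\varepsilon_0(K)$, the ellipticity constant and the $C^4$ bounds of its coefficients are independent of $K$. This is because all terms depending on $K$ carry a factor $\varepsilon$.

### 4.4. The exact solution

Let $Q'=(\mathbb R/2\pi N\mathbb Z)\times(\varepsilon^{-2}t_-,\tau_*+1)$. We claim that there is a positive integer $m$, *independent of $K$*, such that for $\varepsilon\le\varepsilon_0(K)$,
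$$\|\phi\|\le\varepsilon^{-m}\|\mathcal L_a^*\phi\|\qquad\text{for all }\phi\in C_c^\infty(Q').\tag{17}$$

Put $\tau_\varepsilon=-3c^{-1}\log(1/\varepsilon)$. Gårding's and Gronwall's inequalities, applied backwards from $\tau_*+1$, give
$$\|\phi\|_{L^2(\tau\ge\tau_\varepsilon-1)}\le\varepsilon^{-m_1}\|\mathcal L_a^*\phi\|,$$
with $m_1$ independent of $K$. Take a cutoff $\xi(\tau)$ with bounded derivative, equal to $1$ for $\tau\le\tau_\varepsilon-1$ and to $0$ for $\tau\ge\tau_\varepsilon$. On its support $\mathcal L_a-\mathcal L=O(\varepsilon^3)$. Proposition 6 therefore gives
$$\|\xi\phi\|_4\le C\varepsilon^{-2}\big(\|\mathcal L_a^*\phi\|+\|\xi'\phi\|\big)+C\varepsilon\|\xi\phi\|_4.$$
These two estimates prove (17).

Let $Q$ be the closed cylinder obtained by shortening the time interval of $Q'$ by $1$ at each end. Fix $\alpha\in(0,1)$, and use parabolic Hölder spaces in the fast variables. Extend $f\in C^{\alpha,\alpha/4}(Q)$ constantly in time to $Q'$, so that $\|f\|\le C\varepsilon^{-3/2}\|f\|_\infty$.

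By (17) and duality, $\mathcal L_au=f$ is solvable on $Q'$. The solution of least $L^2$ norm depends linearly on $f$ and satisfies $\|u\|\le\varepsilon^{-m}\|f\|$. Interior regularity and Schauder estimates on unit boxes now give a right inverse
$$\mathcal G:C^{\alpha,\alpha/4}(Q)\to C^{4+\alpha,1+\alpha/4}(Q),\qquad\|\mathcal G\|\le\varepsilon^{-m-2}.$$

Write
$$\mathcal R(\gamma^a+\varepsilon u\nu)=\mathcal R(\gamma^a)+\mathcal L_au+\mathcal N(u).$$
We have $\mathcal N(0)=0$. By (7), on a small ball of radius $d$ in $C^{4+\alpha,1+\alpha/4}(Q)$, the map $\mathcal N$ into $C^{\alpha,\alpha/4}(Q)$ has Lipschitz constant at most $Cd$, uniformly in $\varepsilon$.

Take $K=2m+5$. By (16), for small $\varepsilon$ the map $u\mapsto-\mathcal G(\mathcal R(\gamma^a)+\mathcal N(u))$ is a contraction of the ball of radius $\varepsilon^{m+3}$. Its fixed point gives an exact solution $\gamma=\gamma^a+\varepsilon u\nu$. By parabolic regularity, $\gamma$ is smooth for $-T\le t\le\varepsilon^2\tau_*$. It also satisfies (14).

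It remains to check the assertions of the theorem. The elapsed flow time is $t_*=\varepsilon^2(T+\varepsilon^2\tau_*)$, which tends to $0$. Assertion 1 follows from (14), with $C_0=\ell+1$.

At $\tau=\tau_*$, the curve is within $O(\varepsilon)$ of $X(\cdot,0)$, and the tangent directions differ by at most $\eta_1+O(\varepsilon)$. This gives assertion 2 if $\eta_1$ was chosen small enough.

Finally, suppose that the curves $X(\cdot,t)$ are embedded and that $\gamma(x_1,t)=\gamma(x_2,t)$. By (14), $|x_1-x_2|\le C\varepsilon$. Since $\sigma\mathsf h_{y\sigma}$ is bounded in the relevant range, between these two points we have
$$\gamma_x=X_x(x_1,t)\,\mathsf h_y\big(x/\varepsilon,\ \tau/\rho_0(x_1)^4\big)+O(\varepsilon).$$
The curves $\mathsf e$ and $\mathsf h(\cdot,\sigma)$ are embedded, since their real parts are strictly increasing. Compactness and periodicity give $|\mathsf h(y_1,\sigma)-\mathsf h(y_2,\sigma)|\ge c_1|y_1-y_2|$, uniformly for $\sigma$ bounded above. Integrating $\gamma_x$ thus forces $x_1=x_2$ for small $\varepsilon$. This proves Theorem 2. ∎

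## 5. Growing from one point and shrinking to another

By the Gage–Hamilton theorem [6], curve shortening flow contracts a closed convex curve $\Gamma$ to a point $\mathsf p(\Gamma)$, and the rescaled curves converge smoothly to a circle.

**Proposition 7.** *There are $T_0,T_1>0$ and, for all small $\delta\ge0$, smooth solutions $X^\delta$ of (2) on $(-T_0,T_1)$ with the following properties. The curves are embedded and strictly convex, and $X^\delta(\cdot,t)\to0$ in $C^1$ as $t\downarrow-T_0$. The curve $\Gamma_\delta=X^\delta(\cdot,0)$ depends smoothly on $\delta$, $\Gamma_0$ is the unit circle centred at $0$, and*
$$\mathsf p(\Gamma_\delta)=-\tfrac{262}{165}\,\delta^2+O(\delta^3).$$

*Proof.* **Growth.** In complex notation (2) is $X_t=c_*\overline{X_{xx}}\big/\big(X_x\overline{X_x}^{\,3}\big)$. Put
$$X=Re^{ix}\big(1+z(x,\sigma)\big),\qquad R=(1+4c_*t)^{1/4},\qquad\sigma=\log R,\qquad\mathsf D=1-i\partial_x.$$
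The equation becomes
$$z_\sigma=\frac{1+\overline{\mathsf D^2z}}{(1+\mathsf Dz)(1+\overline{\mathsf Dz})^3}-1-z.$$
We take $z=u+iw$, with $u$ even and $w$ odd in $x$. Then
$$u_\sigma=-u_{xx}-4u-2w_x+\operatorname{Re}\mathcal N(z),\qquad w_\sigma=w_{xx}+\operatorname{Im}\mathcal N(z).\tag{18}$$
Here $\mathcal N$ is real analytic in $(z,z_x,z_{xx})$ and vanishes to second order at $0$. For real $z=u$, its quadratic part is
$$6u^2+4uu_{xx}+2iu_xu_{xx}.\tag{19}$$

On functions of $x\in\mathbb S$ and $\sigma\le1$ with continuous Fourier coefficients, use the norm
$$|f|_*=\sum_{j\in\mathbb Z}e^{|j|}\sup_{\sigma\le1}e^{-\sigma}|\hat f_j(\sigma)|.$$
It satisfies $|fg|_*\le C|f|_*|g|_*$.

The linear part of (18) is triangular. On the $j$th mode its rates are $-j^2$ for $w$ and $j^2-4$ for $u$. Given a forcing term, integrate the modes of $w$, and those of $u$ with $|j|\le2$, from $-\infty$. Integrate the remaining modes from $\sigma=1$. A rate $a$ contributes a factor $|a-1|^{-1}$ in the weighted norm. This defines a solution operator $\mathcal K$ with $|\mathcal Kf|_*+|(\mathcal Kf)_{xx}|_*\le C|f|_*$.

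The function
$$\zeta=e^{5\sigma}\cos3x+e^{12\sigma}\cos4x$$
solves the linear system. The implicit function theorem solves $z=\delta\zeta+\mathcal K\mathcal N(z)$, analytically in small $\delta$. The solution is smooth in $x$, and hence in $\sigma$ by the equation. It is $O(\delta e^\sigma)$ in $C^2$. This proves all the assertions except the formula for $\mathsf p$.

Write $z=\delta\zeta+\delta^2(u_2+iw_2)+O(\delta^3)$. The first harmonic of (19) at $u=\zeta$ is
$$e^{17\sigma}(-44\cos x-12i\sin x).$$
So the first harmonic of $u_2+iw_2$ is $e^{17\sigma}(a_1\cos x+ib_1\sin x)$, where
$$17b_1=-b_1-12,\qquad17a_1=-3a_1-2b_1-44.$$
Thus $b_1=-\frac23$ and $a_1=-\frac{32}{15}$. The polar angle of $\Gamma_\delta(x)$ is $x+O(\delta^2)$. Its radial function is therefore
$$1+\delta(\cos3x+\cos4x)+\delta^2u_2(x,0)+O(\delta^3).\tag{20}$$

**Contraction.** Now put $\sigma=-\frac12\log(1-2t)$. A radial graph $\sqrt{1-2t}\,\varrho(x,\sigma)$ moves by curve shortening flow precisely when
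$$\varrho_\sigma=\varrho-\frac{\varrho^2+2\varrho_x^2-\varrho\varrho_{xx}}{\varrho(\varrho^2+\varrho_x^2)}.$$
With $\varrho=1+v$, this reads
$$v_\sigma=v_{xx}+2v-v^2-2vv_{xx}-v_x^2+\text{terms of order at least three}.\tag{21}$$

For real $(a,b)$ near $(1,0)$, let $1+v^0$ be the radial function of $a(\Gamma_\delta-b)$. It is even and depends smoothly on $(\delta,a,b)$. To first order,
$$v^0=\delta(\cos3x+\cos4x)+(a-1)-b\cos x.$$
Repeat the preceding construction for (21), using the norm $\sum_j\sup_{\sigma\ge0}e^\sigma|\hat f_j(\sigma)|$. Integrate the modes $|j|\ge2$ from $\sigma=0$, with the initial values given by $v^0$. Integrate the modes $|j|\le1$ from $+\infty$. This gives an even, decaying solution $v$ that depends smoothly on $(\delta,a,b)$.

The modes $|j|\le1$ of $v(\cdot,0)$ are of second order in $v^0$. Hence the implicit function theorem gives $a=1+O(\delta^2)$ and $b=b_2\delta^2+O(\delta^3)$ such that $v(\cdot,0)=v^0$. For these values $a(\Gamma_\delta-b)$ contracts to the origin, so $b=\mathsf p(\Gamma_\delta)$.

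We have
$$v=\delta\big(e^{-7\sigma}\cos3x+e^{-14\sigma}\cos4x\big)+O(\delta^2).$$
At order $\delta^2$, the first harmonic of the quadratic terms in (21) is $(-1+25-12)e^{-21\sigma}\cos x$. The first harmonic of $v$ at this order is therefore $a_2e^{-21\sigma}\cos x$, where $-21a_2=a_2+12$. Thus $a_2=-\frac6{11}$.

Comparison with (20) at $\sigma=0$ gives $a_1-b_2=a_2$. Hence $b_2=-\frac{32}{15}+\frac6{11}=-\frac{262}{165}$. ∎

## 6. The flow after the corrugations disappear

Theorem 2 gives closeness only in $C^1$, so we need continuous dependence in that topology. The following scale-critical estimate is in the spirit of Koch and Lamm [9].

**Lemma 8.** *Let $\gamma(\cdot,t)$, $0\le t\le T$, be a smooth closed elastic flow. Consider a smooth normal graph $u_0$ over $\gamma(\cdot,0)$, with $\|u_0\|_{C^1}$ sufficiently small. Its flow is a normal graph $u(\cdot,t)$ over $\gamma(\cdot,t)$ on $[0,T]$, and*
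$$\|u(\cdot,t)\|_{C^1}+t^{7/8}\|u(\cdot,t)\|_{C^{4,1/2}}\le C\|u_0\|_{C^1}.$$

*Proof.* The curvature of a normal graph is affine in $u_{xx}$. The graph equation therefore has the form $u_t+\mathcal A(t)u=\mathcal N$, where the left side is linear and parabolic of order four with smooth coefficients, and $\mathcal N$ is a finite sum of terms
$$c(x,t,u,u_x)\,\partial_x^{j_1}u\cdots\partial_x^{j_l}u,\qquad l\ge2,\qquad\sum_i(j_i-1)_+\le3,$$
with $c$ smooth. Let $H(t_1)$ be the supremum over $0<t\le t_1$ of the left side of the asserted estimate. While $H$ is small, interpolation gives
$$t^{3/4}\|\mathcal N\|_{C^0}+t^{7/8}\|\mathcal N\|_{C^{0,1/2}}\le CH^2.$$

Over a time interval of length $d$, the linear evolution operator has the following bounds:

* $C$ from $C^1$ to $C^1$, and $Cd^{-7/8}$ from $C^1$ to $C^{4,1/2}$;
* $Cd^{-1/4}$ from $C^0$ to $C^1$, and $Cd^{-9/8}$ from $C^0$ to $C^{4,1/2}$.

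Apply Duhamel's formula. For the $C^1$ norm, note that $\int_0^t(t-t')^{-1/4}t'^{-3/4}dt'$ is a finite constant. For the $C^{4,1/2}$ norm, use the last bound on $(0,t/2)$ and the Schauder estimate on $(t/2,t)$. We obtain $H\le C\|u_0\|_{C^1}+CH^2$.

Since $u_0$ is smooth, $H$ is continuous and $H(0+)=\|u_0\|_{C^1}$. A continuity argument finishes the proof. ∎

For $\lambda>0$, let $\mathcal U_\lambda$ be the set of smooth closed curves whose $\lambda$-elastic flow is always embedded and converges smoothly to a circle. That circle has radius $(2\lambda)^{-1/2}$. Denote its centre by $\mathsf c_\lambda(\Gamma)$. The ODE for the radius shows that every round circle belongs to $\mathcal U_\lambda$ and keeps its centre.

At a stationary circle, scaled to have radius $1$, the linearised flow is $u_t=-(\partial_s^2+1)^2u$. Its kernel consists exactly of the translations, and the rest of its spectrum is negative. The generalised principle of linearised stability [14, Theorem 2.1] therefore applies. It shows that a flow starting sufficiently $C^4$-close to a stationary circle stays as $C^3$-close to it as we please, and converges to a stationary circle. The convergence is smooth by parabolic regularity.

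Together with Lemma 8, applied on a long time interval, this gives:
$$\mathcal U_\lambda\text{ is }C^1\text{-open among smooth curves, and }\mathsf c_\lambda\text{ is }C^1\text{-continuous on it}.\tag{22}$$

We also need stability that is uniform in $\lambda$. For curves of turning number one, put
$$\Omega=L\int k^2ds-4\pi^2=L\int(k-2\pi/L)^2ds.$$
This is the normalised oscillation of curvature used in [15]. Related estimates of centroid motion by energy dissipation appear in [13].

**Lemma 9.** *There are universal constants $\Omega_0,C>0$ with the following property. If $\Gamma$ has turning number one, $\Omega(\Gamma)<\Omega_0$ and $\int_\Gamma k^2ds\le\lambda L(\Gamma)$, then $\Gamma\in\mathcal U_\lambda$ and*
$$\operatorname{dist}(\mathsf c_\lambda(\Gamma),\Gamma)\le CL(\Gamma).$$

*Proof.* Put $b=L^{-1}\int k^2ds$ and $W=2k_{ss}+k^3-bk$. Let $t_1\in[0,\infty]$ be the first time at which $b=\lambda$. We have $V=-\frac12W+(\lambda-\frac b2)k$, and the first variation formulas give
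$$\Omega'=L\int VW\,ds=-\frac L2\int W^2ds+L\Big(\lambda-\frac b2\Big)\int kW\,ds.$$
Moreover,
$$\int kW\,ds=-2\int k_s^2\,ds+\int(k^2-b)^2ds.$$

We show that the last expression is nonpositive when $\Omega$ is small. Norms below are in $L^2(ds)$. Scale to $L=2\pi$ and write $k=1+f$, so that $\Omega=2\pi\|f\|^2$. After a rotation the tangent angle is $s+g$, where $g_s=f$ and $\int g=0$. Closedness gives $\int e^{is}e^{ig}=0$, and hence
$$\Big|\int e^{is}f\Big|=\Big|\int e^{is}g\Big|\le\tfrac12\|f\|^2.$$
By Fourier series, $\|f\|\le(\frac12+C\|f\|)\|f_s\|$. Since also $\|f\|_\infty\le C\|f_s\|$, we get
$$\|k^2-b\|\le\|k^2-1\|\le(1+C\|f\|)\|f_s\|.$$
This proves the required sign.

Thus $\Omega<\Omega_0$ up to time $t_1$. After rescaling, these curves are $C^1$-close to circles. So they are embedded and enclose an area comparable to $L^2$. The centroid $z(t)$ of the enclosed region therefore satisfies
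$$|z'|\le CL^{-1}\int|V|\,ds\le CL^{-1/2}\|V\|.$$
Varying $E_\lambda$ by dilations about $z$ gives, up to time $t_1$,
$$\tfrac12\lambda L\le\lambda L-\tfrac12\int k^2ds=-\int V\langle\gamma-z,\nu\rangle\,ds\le L^{3/2}\|V\|.$$
Hence $|z'|\le C\lambda^{-1}\|V\|^2=-C\lambda^{-1}E_\lambda'$. The centroid moves by at most $C\lambda^{-1}E_\lambda(\Gamma)\le CL(\Gamma)$. Also $-E_\lambda'\ge\lambda^2/(4L)\ge\lambda^3/(4E_\lambda(\Gamma))$, so $t_1<\infty$.

At time $t_1$ we have $\lambda L^2=4\pi^2+\Omega$. After dilation by $\sqrt\lambda$, the curve is therefore $C^1$-close to a unit circle, and its flow becomes a $1$-elastic flow. Apply (22) at that circle, with $\Omega_0$ small. It follows that $\Gamma\in\mathcal U_\lambda$ and $|\mathsf c_\lambda(\Gamma)-z(t_1)|\le\lambda^{-1/2}$. Finally, $\lambda^{-1/2}\le L(\Gamma)/2\pi$ by the hypothesis. ∎

**Corollary 10.** *If $\Gamma$ is strictly convex and $\Omega(\Gamma)<\Omega_0$, then $\Gamma\in\mathcal U_\lambda$ for large $\lambda$, and $\mathsf c_\lambda(\Gamma)\to\mathsf p(\Gamma)$ as $\lambda\to\infty$.*

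*Proof.* The first assertion follows from Lemma 9.

After rescaling time, (1) is the gradient flow of $\int(1+k^2/(2\lambda))\,ds$. By the theorem of Bellettini, Mantegazza and Novaga [2], these flows with fixed initial curve converge smoothly to curve shortening flow as $\lambda\to\infty$, on compact time intervals before its first singularity.

Given $d>0$, choose a time at which the curve shortening flow of $\Gamma$ lies in $B_d(\mathsf p(\Gamma))$ and has $L<d$ and $\Omega<\Omega_0$. For large $\lambda$, the corresponding slice of the elastic flow has the same properties and satisfies $\int k^2ds\le\lambda L$. Lemma 9 gives $|\mathsf c_\lambda(\Gamma)-\mathsf p(\Gamma)|\le(C+1)d$. ∎

## 7. Proof of Theorem 1

Fix $\lambda$, $r$ and $p$. By Proposition 7, choose $\delta_0>0$ so small that $\mathsf p(\Gamma_{\delta_0})\ne0$ and $\Omega(\Gamma_\delta)<\Omega_0$ for $0\le\delta\le\delta_0$. By Lemma 9, all these curves belong to $\mathcal U_\Lambda$ when $\Lambda$ is large.

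Dilation by $d=\sqrt{\Lambda/\lambda}$, with time multiplied by $d^4$, turns $\Lambda$-elastic flows into $\lambda$-elastic flows. By Corollary 10, we can fix $\Lambda$ so large that
$$d\,|\mathsf c_\Lambda(\Gamma_{\delta_0})|>|p|.$$
Since $\mathsf c_\Lambda(\Gamma_0)=0$, the continuity in (22) gives $\delta\in[0,\delta_0]$ with $d\,|\mathsf c_\Lambda(\Gamma_\delta)|=|p|$. After rotating $X^\delta$, we may assume that $d\,\mathsf c_\Lambda(\Gamma_\delta)=p$.

Choose $T<T_0$ so close to $T_0$ that $X^\delta(\cdot,-T)$ lies in $B_{r/(4d)}(0)$ and has length less than $r/(C_0d)$. Apply Theorem 2 to $X^\delta$, with parameter $\Lambda$ and with $\eta$ small.

The resulting initial curve $\gamma_0$ lies in $B_{r/(2d)}(0)$ and has length less than $r/d$. Its flow is embedded up to time $t_*$, when it is a normal graph over $\Gamma_\delta$ with $C^1$ norm less than $\eta$. By (22), for small $\eta$ we have
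$$\gamma_0\in\mathcal U_\Lambda,\qquad|d\,\mathsf c_\Lambda(\gamma_0)-p|<r/2.$$

The curve $d\gamma_0+p-d\,\mathsf c_\Lambda(\gamma_0)$ therefore lies in $B_r(0)$ and has length less than $r$. Its $\lambda$-elastic flow stays embedded and converges smoothly to the circle of radius $(2\lambda)^{-1/2}$ centred at $p$. ∎
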